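\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ebad}{E_{\mathrm{bad}}}

\title[Hypergraphs, random signs and sparsifiers]{Hypergraphs, random signs and linear-size sparsifiers of $p$-Laplacians}
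\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for each fixed $\eps>0$, every weighted hypergraph on $n$ vertices has a $(1\pm\eps)$ spectral sparsifier, and hence a cut sparsifier, with $O(n)$ hyperedges. The constant does not depend on the sizes of the hyperedges or on the weights.

The same holds for the energy of the $p$-Laplacian, for every finite $p$. For $p\geq 2$ there is a reweighted sub-hypergraph with $O_p(\eps^{-60p}n)$ hyperedges that preserves the $p'$-energy of every function for all $p'\in[1,p]$. The exponent of $1/\eps$ must be at least $p$, even for graphs.

The proof uses a net and a union bound, as does the nonlinear form of the Kahn--Szemer\'edi method with which Dru\c{t}u and Mackay estimated eigenvalues of $p$-Laplacians of random graphs. We construct a net for sums of energies, by separating light coordinates from heavy ones at every scale, and combine it with a partial colouring argument.
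\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Much of the geometry of a finite graph is recorded by the energies of functions on its vertices: the sizes of its cuts, the spectrum of its Laplacian, its Poincar\'e constants. Sparsification asks how many edges are needed to reproduce all these energies up to a small relative error. For the complete graph the answer is provided by expanders. In this paper we study the problem for arbitrary hypergraphs, and for energies that need not be quadratic.

\begin{definition}
A \emph{weighted hypergraph} $H=(V,E,w)$ consists of a finite set $V$, a finite family $E$ of non-empty subsets of $V$ (repetitions are allowed), and weights $w_e>0$. Its \emph{rank} is the largest size of a hyperedge. For $p\geq1$ the \emph{$p$-energy} of $x\in\R^V$ is
\[
\cE_p^H(x)=\sum_{e\in E}w_e\osc_e(x)^p,\qquad\text{where }\osc_e(x)=\max_{u,v\in e}|x_u-x_v|.
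\]
\end{definition}

For a graph this is the energy whose gradient defines the $p$-Laplacian. When $x$ is the indicator function of a set, it is the weight of the hyperedges cut by that set.

\begin{definition}
An \emph{$(\eps,p)$-sparsifier} of $H$ is a weighted hypergraph $H'=(V,E',w')$ with $E'\subseteq E$ such that
\[
(1-\eps)\,\cE_p^H(x)\leq\cE_p^{H'}(x)\leq(1+\eps)\,\cE_p^H(x)\qquad\text{for all }x\in\R^V.
\]
For $p=2$ it is called a \emph{spectral sparsifier}. If the inequalities are only required for indicator functions, it is called a \emph{cut sparsifier}.
\end{definition}

Write $n=|V|$. Bencz\'ur and Karger \cite{BK} found cut sparsifiers of graphs with $O(\eps^{-2}n\log n)$ edges. Spectral sparsifiers were introduced by Spielman and Teng \cite{ST}, and Batson, Spielman and Srivastava \cite{BSS} showed that for graphs $O(\eps^{-2}n)$ edges suffice. Their argument uses the fact that the energy is a quadratic form, which fails for hypergraphs even when $p=2$.

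For hypergraphs of rank $r$, Kogan and Krauthgamer \cite{KoK} obtained cut sparsifiers with $O(\eps^{-2}n(r+\log n))$ hyperedges. Chen, Khanna and Nagda \cite{CKN} improved this to $O(\eps^{-2}n\log n)$. Spectral sparsification of hypergraphs begins with Soma and Yoshida \cite{SY}. After work of Bansal, Svensson and Trevisan \cite{BST} and of Kapralov, Krauthgamer, Tardos and Yoshida \cite{KKTY}, the bound $O(\eps^{-2}n\log n\log r)$ was proved independently by Lee \cite{Lee} and by Jambulapati, Liu and Sidford \cite{JLS}. These are the best general bounds of which we are aware. They come from independent sampling, which needs of the order of $n\log n$ samples already for the complete graph, and they leave the following question open.

\begin{question}\label{q:hyper}
Fix $\eps>0$. Does every hypergraph have a spectral sparsifier, or at least a cut sparsifier, with $O(n)$ hyperedges?
\end{question}

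For $p>2$ there is a further difficulty. A general $n$-dimensional subspace of $L^p$ may need of the order of $n^{p/2}$ coordinates (see \cite{BLM}), so any better bound has to use the structure of a graph. For sums of powers of general norms see \cite{JLLS}, and for earlier work on $\ell^p$ sparsification of graphs see \cite{ABKS,KaK}.

\begin{question}\label{q:p}
Fix $\eps>0$ and $p>2$. Does every graph have an $(\eps,p)$-sparsifier with $O(n)$ edges?
\end{question}

\subsection{Sparsifiers of linear size}

Our main result gives a positive answer to both questions.

\begin{theorem}\label{thm:main}
For every $p\geq2$ there is a constant $C_p$ such that the following holds for all $\eps\in(0,1)$. Every weighted hypergraph on $n$ vertices has a reweighted sub-hypergraph with at most
\[
C_p\,\eps^{-60p}\,n
\]
hyperedges that is an $(\eps,p')$-sparsifier for every $p'\in[1,p]$.
\end{theorem}

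\begin{corollary}\label{cor:spectral}
Every weighted hypergraph on $n$ vertices, of any rank, has a spectral sparsifier with $O(\eps^{-120}n)$ hyperedges. In particular it has a cut sparsifier of that size.
\end{corollary}

The dependence on $n$ is optimal, as one sees by taking a tree. The exponent of $\eps$ has the correct order of growth in $p$.

\begin{proposition}\label{prop:lower}
Let $p\geq1$, $\eps\in(0,1)$ and $n\geq2$. Every $(\eps,p)$-sparsifier of the complete graph $K_n$ has at least $\frac n2\min\{(6\eps)^{-p},\,\eps(n-1)\}$ edges.
\end{proposition}

\begin{remark}
We have not tried to reduce the constant $60$, and we do not obtain the bound $O(\eps^{-2}n)$ that one might hope for when $p=2$. Thus Corollary~\ref{cor:spectral} improves on \cite{CKN,Lee,JLS} when $\eps$ is fixed, or is at least a small negative power of $\log n$, but not for smaller $\eps$. Our proof is an existence proof, and we make no claim about efficient algorithms.
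\end{remark}

\subsection{Eigenvalues of $p$-Laplacians}

For a connected weighted graph $G$ with weighted degrees $d_v$, and $p>1$, the first positive eigenvalue of the normalised $p$-Laplacian is
\begin{equation}\label{eq:rayleigh}
\lambda_{1,p}(G)=\inf_{x\text{ non-constant}}\ \frac{\cE^G_p(x)}{\inf_{c\in\R}\sum_vd_v|x_v-c|^p}.
\end{equation}
Dru\c{t}u and Mackay \cite{DM} proved that sparse random graphs have $\lambda_{1,p'}$ bounded below by nearly $1$, its limiting value for complete graphs, for all $p'$ in an interval $[2,p]$. Theorem~\ref{thm:main} gives a counterpart in which any graph may take the place of the complete graph.

\begin{corollary}\label{cor:eigen}
Let $p\geq2$ and $\eps\in(0,1)$. Every connected weighted graph $G$ on $n\geq2$ vertices has a reweighted subgraph $G'$ with at most $C_p\eps^{-60p}n$ edges such that, for all $p'\in(1,p]$,
\[
\frac{1-\eps}{1+\eps}\leq\frac{\lambda_{1,p'}(G')}{\lambda_{1,p'}(G)}\leq\frac{1+\eps}{1-\eps}.
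\]
\end{corollary}

\subsection{Nets and random signs}

The results of \cite{DM}, which motivate ours, show that the method of Kahn and Szemer\'edi \cite{FKS} does not need linearity. One approximates the test functions by a net whose size is exponential in the number of vertices, controls the random $p$-energy on the net by a union bound, and treats light and heavy terms separately. In \cite{DM} this is done for one function at a time, on a graph that is a very good expander. We have no spectral gap at our disposal, and our net and union bound apply to sums of arbitrarily many energies, normalised hyperedge by hyperedge.

\begin{definition}\label{def:width}
Fix $p$. Let $\cC(H)\subseteq\R^E$ be the convex cone of all vectors $a$ of the form
\begin{equation}\label{eq:cone}
a_e=w_e\sum_{k\in I}\osc_e(x^k)^p,\qquad I\text{ finite},\quad x^k\in\R^V.
\end{equation}
For $s\in\R^E$ put
\[
W_H(s)=\sup\{\langle s,a\rangle: a\in\cC(H),\ \|a\|_\infty\leq1\}.
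\]
The \emph{width} of $H$ is $\omega(H)=\bE\,W_H(s)$, where $s$ is uniformly distributed in $[-1,1]^E$.
\end{definition}

\begin{theorem}\label{thm:width}
Let $p\geq2$ and $0<\delta\leq\frac1{10}$. Every weighted hypergraph $H$ with $n$ vertices and $m$ hyperedges satisfies
\[
\omega(H)\leq10\,\delta m+C_p\,\delta^{-4p-49}\,n.
\]
\end{theorem}

The heart of the matter is that the net must not depend on the number of functions in \eqref{eq:cone}, nor on the rank. We regard these functions as the coordinates of a single map, and describe that map along a tree of scales. At each scale the light coordinates are discarded, and the heavy ones are recorded under short random names. The lengths of the names are governed by a greedy cover by hyperedges, and this is what removes the rank.

Several other ingredients have earlier sources. Deleting edges by repeated partial colouring is the approach of Reis and Rothvoss \cite{RR1}, and the pigeonhole step goes back to Beck \cite{Beck}. The passage from one-sided estimates on all sets of coordinates to a two-sided volume estimate follows an idea in the work of Reis and Rothvoss on $\ell^1$ sparsifiers \cite{RR2}. Correcting a random choice by duality is in the spirit of Bourgain and Tzafriri \cite{BT}. The random rescaling in Section~\ref{sec:net} is the precision sampling of Andoni, Krauthgamer and Onak \cite{AKO}. The extremal argument in Section~\ref{sec:growth} is of the kind used by Koml\'os and Szemer\'edi \cite{KS}, and trees of rounded displacements were used for metric compression by Indyk and Wagner \cite{IW}. We prove all of these steps in the form in which we need them.

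\subsection{Plan of the paper}

Section~\ref{sec:energies} contains elementary facts about energies, including Proposition~\ref{prop:lower}. In Section~\ref{sec:signs} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:width}. Section~\ref{sec:net} reduces Theorem~\ref{thm:width} to the construction of a net for unweighted hypergraphs. That construction occupies Sections~\ref{sec:growth} and~\ref{sec:heavy}.

\subsection{Notation}

The symbols $C_p$ and $C_q$ denote constants, at least $1$, that depend only on their subscript and may change from line to line. Logarithms are natural unless a base is shown. We write $\one$ for the vector with all entries $1$, and $\one_A$ for the indicator vector of a set $A$. For $F\subseteq E$, the weighted hypergraph $(V,F,w|_F)$ is denoted by $H_F$.

\section{Energies and $p$-Laplacians}\label{sec:energies}

\subsection{Varying $p$}

It is enough to treat the largest exponent.

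\begin{lemma}\label{lem:vary}
An $(\eps,p)$-sparsifier is an $(\eps,p')$-sparsifier for every $p'\in[1,p]$.
\end{lemma}

\begin{proof}
Suppose that $1<p'<p$. For $t\in\R$ and $\rho>0$, let $x^{t,\rho}=\min(\max(x,t),t+\rho)$. Then $\osc_e(x^{t,\rho})$ is the length of $[\min_ex,\max_ex]\cap[t,t+\rho]$. Hence
\[
\int_0^\infty\!\!\int_\R\osc_e(x^{t,\rho})^p\,\rho^{p'-p-2}\,dt\,d\rho
\]
depends only on $L=\osc_e(x)$, and is homogeneous of degree $p'$ in $L$. It is finite, because the integral of $\osc_e(x^{t,\rho})^p$ over $t$ is at most $(L+\rho)\min(L,\rho)^p$. So it equals $cL^{p'}$ with $c=c(p,p')\in(0,\infty)$. Integrating the sparsifier inequalities for the functions $x^{t,\rho}$ proves the claim. The case $p'=1$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eigen}, given Theorem~\ref{thm:main}]
The weighted degree of a vertex is the energy of its indicator function. Thus the numerator and the denominator in \eqref{eq:rayleigh} both change by a factor in $[1-\eps,1+\eps]$.
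\end{proof}

\subsection{Complete graphs}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Give each edge of $K_n$ the weight $1/(n-1)$. In a sparsifier $G'$ all weighted degrees lie in $[1-\eps,1+\eps]$. Let $v$ be a vertex of $G'$ with $d\geq1$ neighbours, and suppose that $d\leq\eps(n-1)$. Put $t=d^{-1/p}$, and let $x$ equal $1$ at $v$, $t$ at the neighbours of $v$, and $0$ elsewhere. Then
\begin{align*}
\cE_p^{G'}(x)&\leq(1+\eps)\big((1-t)^p+dt^p\big)\leq2+2\eps-t,\\
\cE_p^{K_n}(x)&\geq\Big(1-\frac d{n-1}\Big)(1+dt^p)\geq2(1-\eps).
\end{align*}
Therefore $2+2\eps-t\geq2(1-\eps)^2$, which gives $t\leq6\eps$ and $d\geq(6\eps)^{-p}$. The proposition follows by summing over $v$.
\end{proof}

\section{Sparsifying with random signs}\label{sec:signs}

In this section we prove Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:width}. The link between the two is the following statement, which uses only that $\cC(H)$ is a convex cone of non-negative vectors.

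\begin{proposition}\label{prop:signs}
Let $\eps\in(0,1)$, and let $H$ have $m\geq10$ hyperedges. Suppose that $\omega(H_F)\leq\eps^2m/2000$ for every $F\subseteq E$. Then there is $s\in\{-1,0,1\}^E$, with at least $m/8$ entries equal to $-1$, such that
\[
|\langle s,a\rangle|\leq2\eps\,\langle\one,a\rangle\qquad\text{for all }a\in\cC(H).
\]
\end{proposition}

\subsection{Correcting a random vector}

\begin{lemma}\label{lem:dual}
For every $s\in\R^E$ there is $d\in[0,\infty)^E$ with $\|d\|_1=W_H(s)+W_H(-s)$ such that $|\langle s,a\rangle|\leq\langle d,a\rangle$ for all $a\in\cC(H)$.
\end{lemma}

\begin{proof}
We may assume $E\neq\emptyset$. Let $\Sigma$ be the simplex of non-negative vectors with sum $W_H(s)$. For each $a\in\cC(H)$,
\[
\max_{d\in\Sigma}\langle d-s,a\rangle=W_H(s)\|a\|_\infty-\langle s,a\rangle\geq0.
\]
Apply the minimax theorem to the compact convex set $\Sigma$ and the convex set $\{a\in\cC(H):\|a\|_1\leq1\}$. It gives $d^+\in\Sigma$ with $\langle s,a\rangle\leq\langle d^+,a\rangle$ on $\cC(H)$. In the same way we obtain $d^-$ for $-s$, and we take $d=d^++d^-$.
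\end{proof}

\subsection{A volume estimate}

Let $\mu$ be the uniform probability measure on $[-1,1]^E$. For $b\in\R^E$ define
\[
L(b)=\{s\in[-1,1]^E:\ |\langle s,a\rangle|\leq\langle b,a\rangle\text{ for all }a\in\cC(H)\},
\]
and put $\psi(b)=\log\mu(L(b))$.

\begin{lemma}\label{lem:volume}
Under the hypotheses of Proposition~\ref{prop:signs}, $\psi(\eps\one)\geq-m/10$.
\end{lemma}

\begin{proof}
The set $\{(b,s):s\in L(b)\}$ is convex, so $\psi$ is concave by the Brunn--Minkowski inequality. It is finite whenever all $b_e>0$, since $L(b)$ then contains a box. Hence there is $\lambda\in\R^E$ such that
\begin{equation}\label{eq:super}
\psi(\eps\one)\geq\psi(b)-\langle\lambda,b-\eps\one\rangle\qquad\text{for all }b.
\end{equation}
We choose $b$ according to $\lambda$. Put
\[
\Lambda=\frac2\eps\log\frac2\eps\leq\frac4{\eps^2},\qquad F=\{e:\lambda_e\leq\Lambda\}.
\]

Let $s$ be uniform in $[-1,1]^F$. By Markov's inequality, with probability at least $\frac12$ we have $W_{H_F}(s)+W_{H_F}(-s)\leq\eps^2m/500$. For such an $s$, take $d$ from Lemma~\ref{lem:dual} applied to $H_F$, and let $k_e=\lfloor d_e/\eps\rfloor$. Then $\sum_ek_e\leq\eps m/500$, and
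\begin{equation}\label{eq:onF}
|\langle s,a\rangle|\leq\sum_{e\in F}\eps(1+k_e)a_e\qquad\text{for all }a\in\cC(H_F).
\end{equation}
The sum of $100^{-\sum k_e}$ over all non-negative integer vectors $k$ indexed by $F$ is at most $(100/99)^m$. So the number of vectors $k$ that can occur is at most $100^{m/500}(100/99)^m\leq e^{m/50}$. Thus one of them satisfies \eqref{eq:onF} for a set of $s$ of probability at least $\frac12e^{-m/50}$.

Using this $k$, put $b_e=\eps(1+k_e)$ for $e\in F$, and $b_e=\eps/2$ for $e\notin F$. If $s|_F$ satisfies \eqref{eq:onF} and $|s_e|\leq\eps/2$ for $e\notin F$, then $s\in L(b)$. Therefore
\[
\psi(b)\geq-\log2-\frac m{50}-|E\setminus F|\log\frac2\eps.
\]
On the other hand,
\[
\langle\lambda,b-\eps\one\rangle\leq\Lambda\,\frac{\eps^2m}{500}-|E\setminus F|\,\frac{\Lambda\eps}2\leq\frac m{125}-|E\setminus F|\log\frac2\eps.
\]
Now \eqref{eq:super} gives $\psi(\eps\one)\geq-\log2-\frac m{50}-\frac m{125}$, which is at least $-\frac m{10}$ because $m\geq10$.
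\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:signs}]
The set $L=L(\eps\one)$ is convex and symmetric, and its Lebesgue measure is at least $2^me^{-m/10}$. The cubes $v-[0,1]^E$, for $v\in\{0,1\}^E$, tile $[-1,1]^E$. By averaging, there is $z\in[0,1]^E$ such that $v-z\in L$ for at least $2^me^{-m/10}$ choices of $v$.

By Hoeffding's inequality, a Hamming ball of radius $m/4$ has at most $2^me^{-m/8}$ points. So two of these choices, $v$ and $v'$, differ in more than $m/4$ places. The vectors $\pm(v-v')$ lie in $2L$, and one of them has at least $m/8$ entries equal to $-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $\alpha=60p$. Let $\eps'\in(0,1)$, and apply Theorem~\ref{thm:width} to each $H_F$ with $\delta=(\eps')^2/22000$. Since $2(4p+50)\leq\alpha$, there is a constant $A_p\geq10$ such that the hypotheses of Proposition~\ref{prop:signs} hold for $\eps'$ whenever $m\geq A_p(\eps')^{-\alpha}n$. Replacing $w_e$ by $(1+s_e)w_e$, and deleting the hyperedges of weight zero, we then obtain a $(2\eps',p)$-sparsifier with at most $7m/8$ hyperedges.

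We repeat this step. If the current hypergraph has $m_j$ hyperedges, we use $\eps_j=(A_pn/m_j)^{1/\alpha}$. We continue for as long as $\eps_j\leq c\eps$, where $c=\frac14\big(1-(7/8)^{1/\alpha}\big)$. As $\eps_j\leq(7/8)^{1/\alpha}\eps_{j+1}$, the values that are used add up to at most $\eps/4$. So the products $\prod_j(1\pm2\eps_j)$ lie in $[1-\eps,1+\eps]$, and the final hypergraph is an $(\eps,p)$-sparsifier of $H$. It has at most $A_p(c\eps)^{-\alpha}n$ hyperedges. Lemma~\ref{lem:vary} completes the proof. \qed

\section{Approximating on finite sets}\label{sec:net}

We now turn to Theorem~\ref{thm:width}. For a finite set $I$ and a map $Y=(y^k)_{k\in I}:V\to\R^I$, write
\[
M_e(Y)=\max_{k\in I}\osc_e(y^k)
\]
for the $\ell^\infty$-diameter of $Y(e)$.

\begin{definition}\label{def:tame}
Let $q\geq2$ and $0<\theta\leq T$. The map $Y$ is \emph{$(T,\theta)$-tame} on a hypergraph $(V,E)$ if, for every $e\in E$,
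\begin{itemize}
\item[(a)] $\|Y(u)-Y(v)\|_q\leq T$ for all $u,v\in e$;
\item[(b)] the set $K_e=\{k\in I:\osc_e(y^k)\geq\theta\}$ has at most $(T/\theta)^q$ elements.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:net}
Let $(V,E)$ have $N$ vertices and $m$ hyperedges, each with at least two vertices. Let $\beta\in(0,1)$ and $D\geq1$. There is a finite set $\cN\subseteq\R^E$ with
\[
\log|\cN|\leq C_q\,(T/\theta)^{2q}\log(2/\beta)\,\frac mD
\]
and the following property. For every finite $I$ and every $(T,\theta)$-tame map $Y:V\to\R^I$, there is $\widehat M\in\cN$ such that $|\widehat M_e-M_e(Y)|\leq22\theta$ for all but at most $\beta m+DN$ hyperedges.
\end{proposition}

This proposition is proved in Sections~\ref{sec:growth} and~\ref{sec:heavy}. Here we deduce Theorem~\ref{thm:width} from it, by showing that each $a\in\cC(H)$ with $\|a\|_\infty\leq1$ is close to a multiple of an average of indicator vectors from a small family $\cA$. We fix
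\begin{equation}\label{eq:param}
q=2p,\qquad T=\delta^{-10/p},\qquad\theta=\frac\delta{136\,p},\qquad R=\frac{16\,n}{\theta\delta^2}.
\end{equation}
With $C_q$ the constant in Proposition~\ref{prop:net}, we also put
\begin{equation}\label{eq:D}
D=C_q\,(T/\theta)^{2q}\log(2/\delta^2)\,\delta^{-4}\leq C_p\,\delta^{-4p-45}.
\end{equation}
The \emph{length} of a hyperedge is $\ell_e=w_e^{-1/p}$. For $i\in\mathbb Z$, let $E_i$ be the class of hyperedges with $2^{i-1}<\ell_e\leq2^i$. Only indices with $E_i\neq\emptyset$ will be considered.

\subsection{Random rescaling}

Let $a$ be as in \eqref{eq:cone}, with $\|a\|_\infty\leq1$. Take independent random variables $t_k$, $k\in I$, uniform in $(0,1)$, and set
\[
y^k=(\delta/t_k)^{1/p}x^k,\qquad Y=(y^k)_{k\in I},\qquad\Gamma_e=\Big(\sum_{k\in I}\osc_e(y^k)^q\Big)^{1/q}.
\]

\begin{lemma}\label{lem:rescale}
For every hyperedge $e$ and every $\lambda>0$,
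\begin{gather}
\bP\big(M_e(Y)\geq(1+\delta/p)\ell_e\big)\geq\delta a_e-2\delta^2,\label{eq:low}\\
\bP\big(M_e(Y)\geq(1-\delta/p)\ell_e\big)\leq\delta a_e+2\delta^2,\label{eq:up}\\
\bP(\Gamma_e>\lambda\ell_e)\leq2\delta\lambda^{-p}.\label{eq:tail}
\end{gather}
In particular $\bE\,\Gamma_e\leq2\ell_e$.
\end{lemma}

\begin{proof}
Put $\alpha_k=\delta w_e\osc_e(x^k)^p$, so that $\sum_k\alpha_k=\delta a_e\leq\delta$. The variables $o_k=\osc_e(y^k)/\ell_e=(\alpha_k/t_k)^{1/p}$ are independent, and $\bP(o_k\geq\lambda)=\min(1,\alpha_k\lambda^{-p})$. So if $\xi=\delta a_e\lambda^{-p}\leq1$, the probability that some $o_k$ is at least $\lambda$ lies between $\xi-\xi^2$ and $\xi$. This gives \eqref{eq:low} and \eqref{eq:up}, because $(1+\delta/p)^{-p}\geq1-\delta$ and $(1-\delta/p)^{-p}\leq1+2\delta$.

Next, for $\alpha_k>0$,
\[
\bE\big[o_k^{2p};\,o_k<\lambda\big]\leq\int_{\alpha_k\lambda^{-p}}^\infty(\alpha_k/t)^2\,dt=\alpha_k\lambda^p.
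\]
By Markov's inequality, the probability that all $o_k<\lambda$ and $\sum_ko_k^{2p}>\lambda^{2p}$ is at most $\delta\lambda^{-p}$. The probability that some $o_k\geq\lambda$ has the same bound, and \eqref{eq:tail} follows. The last claim is obtained by integrating \eqref{eq:tail}, using $p\geq2$.
\end{proof}

Let $\Ebad=\{e:\Gamma_e>T\ell_e\}$. By \eqref{eq:tail} its expected size is at most $\delta^{10}m$. Hence, with probability at least $1-\delta^2$,
\begin{equation}\label{eq:bad}
|\Ebad|\leq\delta^8m.
\end{equation}

\subsection{Removing the weights}

We first build a forest $\cT$ on $V$ that depends only on $H$. Go through the hyperedges in order of increasing length. For each hyperedge $e$, add pairs of vertices of $e$ that join distinct components, until $e$ lies in one component. If the pair $\tau$ is added for a hyperedge in $E_i$, put $i(\tau)=i$. The forest has fewer than $n$ edges. Every hyperedge in $E_i$ lies in one component of the subforest $\cT_i$ formed by the edges with $i(\tau)\leq i$.

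Give the edge $\tau=\{u,v\}$ the random length $\|Y(u)-Y(v)\|_q$. By Lemma~\ref{lem:rescale}, its expected length is at most $2^{i(\tau)+1}$.

For each $i$ we now cut $\cT_i$ into small parts. Root each of its components, and define the height of a vertex to be the length of its path to the root. Divide $\R$ into half-open intervals of length $\theta2^{i-1}$, with a uniformly random shift. Cut every edge whose ends have heights in different intervals, and call the resulting components \emph{$i$-parts}. Each vertex of an $i$-part is joined to the vertex of that part nearest the root by a path of length less than $\theta2^{i-1}$. Hence
\begin{equation}\label{eq:part}
\|Y(u)-Y(v)\|_q\leq\theta2^i\qquad\text{whenever $u,v$ lie in the same $i$-part.}
\end{equation}

Let $\cJ$ be the set of pairs $(\tau,i)$, with $i\geq i(\tau)$, such that $\tau$ is cut in $\cT_i$. A given pair belongs to $\cJ$ with probability at most $4\cdot2^{i(\tau)-i}/\theta$. So the quantity
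\[
\|\cJ\|=\sum_{(\tau,i)\in\cJ}\big(1+i-i(\tau)\big)
\]
has expectation at most $(4n/\theta)\sum_{g\geq0}(1+g)2^{-g}=16n/\theta$. Thus, with probability at least $1-\delta^2$,
\begin{equation}\label{eq:cuts}
\|\cJ\|\leq R.
\end{equation}

\subsection{The net and its size}

Call a pair $(\Ebad,\cJ)$ \emph{admissible} if it satisfies \eqref{eq:bad} and \eqref{eq:cuts}. There are at most $\exp\big(\delta^8m\log(e/\delta^8)\big)\leq\exp(2\delta^4m)$ choices for $\Ebad$. The sum of $\exp(-\|\cJ\|)$ over all possible sets $\cJ$ is at most $\prod_{g\geq1}(1+e^{-g})^n\leq e^n$. So there are at most $e^{R+n}$ choices for $\cJ$.

An admissible pair determines, for each $i$, an unweighted hypergraph $H_i$. Its vertices are the $i$-parts in those components of $\cT_i$ where at least one edge is cut. Each $e\in E_i\setminus\Ebad$ that meets two or more $i$-parts gives a hyperedge of $H_i$, consisting of the parts it meets. If $N_i$ is the number of vertices of $H_i$, then
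\begin{equation}\label{eq:Ni}
\sum_iN_i\leq2|\cJ|\leq2R.
\end{equation}

Let $\cN_i$ be the net that Proposition~\ref{prop:net} provides for $H_i$, for $(3T,3\theta)$-tame maps, with $\beta=\delta^2$ and with $D$ as in \eqref{eq:D}. Then $\sum_i\log|\cN_i|\leq\delta^4m$. To a choice of vectors $\widehat M^i\in\cN_i$ we associate the set
\begin{equation}\label{eq:A}
A=\bigcup_i\ \{e\in E_i:\ e\text{ gives a hyperedge of }H_i\text{ and }2^i\widehat M^i_e\geq\ell_e\}.
\end{equation}
Let $\cA$ consist of the empty set and of all sets \eqref{eq:A}, over all admissible pairs. This family does not depend on $a$, and
\begin{equation}\label{eq:size}
\log|\cA|\leq3\delta^4m+3R.
\end{equation}

\begin{lemma}\label{lem:average}
For every $a\in\cC(H)$ with $\|a\|_\infty\leq1$ there is a random set $A\in\cA$ such that
\[
\|\bE\,\one_A-\delta a\|_1\leq6\delta^2m+2DR.
\]
\end{lemma}

\begin{proof}
Carry out the random construction above. If $(\Ebad,\cJ)$ is not admissible, take $A=\emptyset$ and call every hyperedge \emph{exceptional}. This happens with probability at most $2\delta^2$.

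Otherwise, define $Y_i$ on the vertices of $H_i$ by evaluating $2^{-i}Y$ at one chosen vertex of each $i$-part. Suppose that $e$ gives a hyperedge of $H_i$, so that $\Gamma_e\leq T2^i$. By \eqref{eq:part}, the $\ell^q$-diameter of its image under $Y_i$ is at most $T+2\theta\leq3T$. Also, the oscillation of the $k$th coordinate of $Y_i$ on this hyperedge differs from $2^{-i}\osc_e(y^k)$ by at most $2\theta$. So at most $(T/\theta)^q$ of these oscillations reach $3\theta$, and $Y_i$ is $(3T,3\theta)$-tame.

Choose $\widehat M^i\in\cN_i$ for $Y_i$ as in Proposition~\ref{prop:net}, and let $A$ be the set \eqref{eq:A}. Call a hyperedge exceptional if it lies in $\Ebad$, or if the estimate of that proposition fails for it. By \eqref{eq:bad} and \eqref{eq:Ni} there are at most $2\delta^2m+2DR$ of these.

Let $e\in E_i$ be non-exceptional. If it gives a hyperedge of $H_i$, then
\[
|2^i\widehat M^i_e-M_e(Y)|\leq68\theta2^i<(\delta/p)\ell_e.
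\]
If it does not, then it lies in a single $i$-part, so $M_e(Y)\leq\theta2^i$ and $e\notin A$. In both cases $e\in A$ when $M_e(Y)\geq(1+\delta/p)\ell_e$, and $e\notin A$ when $M_e(Y)<(1-\delta/p)\ell_e$. By \eqref{eq:low} and \eqref{eq:up}, every hyperedge therefore satisfies
\[
|\bP(e\in A)-\delta a_e|\leq2\delta^2+\bP(e\text{ is exceptional}).
\]
The expected number of exceptional hyperedges is at most $4\delta^2m+2DR$, and the lemma follows by summing over $e$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:width}}

By Lemma~\ref{lem:average}, every $s\in[-1,1]^E$ satisfies
\[
W_H(s)\leq\delta^{-1}\max_{A\in\cA}\langle s,\one_A\rangle+6\delta m+2DR/\delta.
\]
For uniformly random $s$ we have $\bE\exp(t\langle s,\one_A\rangle)\leq\exp(t^2m/2)$ for all real $t$. So the expected maximum is at most $\sqrt{2m\log|\cA|}$. By \eqref{eq:size},
\[
\delta^{-1}\sqrt{2m\log|\cA|}\leq\sqrt6\,\delta m+\delta^{-1}\sqrt{6mR}\leq4\delta m+2R/\delta^3.
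\]
Thus $\omega(H)\leq10\delta m+2R/\delta^3+2DR/\delta$. The theorem now follows from \eqref{eq:param} and \eqref{eq:D}. \qed

\section{Sub-hypergraphs of polynomial growth}\label{sec:growth}

We begin the proof of Proposition~\ref{prop:net} by splitting the hypergraph into pieces in which balls grow faster than a prescribed polynomial. Distances in a connected hypergraph are measured in the graph that joins any two vertices lying in a common hyperedge.

\begin{lemma}\label{lem:pieces}
Let $\kappa>1$ and $D\geq1$, and put $c_\kappa=(2^{\kappa+1}\kappa)^{-\kappa}$. Let $(V,E)$ have $N$ vertices, and suppose that every hyperedge has at least two vertices. After discarding at most $DN$ hyperedges, the rest can be partitioned into the hyperedge families of connected hypergraphs $(S,F)$, with $S\subseteq V$, such that
\begin{itemize}
\item[(a)] $|F|\geq D|S|/2$;
\item[(b)] for every $j\geq0$, each ball of radius $2^j$ in $(S,F)$ has more than $|S|/2$ vertices or has at least $c_\kappa2^{\kappa j}$ vertices.
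\end{itemize}
\end{lemma}

\begin{proof}
It suffices to find one such $(S,F)$ whenever more than $DN$ hyperedges remain, since we can remove $F$ and repeat.

Put $f(t)=t-\frac12t^{1-1/\kappa}$, so that $t/2\leq f(t)\leq t$ for $t\geq1$. Let $e(B)$ be the number of remaining hyperedges contained in $B$. Choose a minimal non-empty set $S\subseteq V$ with $e(S)\geq Df(|S|)$, and let $F$ consist of the remaining hyperedges contained in $S$. Then (a) holds, and $|S|\geq2$.

Suppose that $B\subset S$ has size $b$ with $1\leq b\leq|S|/2$, and put $b'=|S|-b$. By minimality, the number of hyperedges of $F$ that meet both $B$ and $S\setminus B$ is at least
\begin{equation}\label{eq:cross}
\frac D2\Big(b^{1-1/\kappa}+(b')^{1-1/\kappa}-(b+b')^{1-1/\kappa}\Big)\geq\frac D{2\kappa}\,b^{1-1/\kappa}.
\end{equation}
Here we used the mean value theorem and $b'\geq b$. In particular $(S,F)$ is connected.

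Fix a centre, let $B_\rho$ be the ball of radius $\rho$, and write $b_j=|B_{2^j}|$. Suppose that $b_{j+1}\leq|S|/2$. For each integer $\rho$ with $2^j\leq\rho<2^{j+1}$, the hyperedges that cross the boundary of $B_\rho$ lie in $B_{\rho+1}$ but not in $B_\rho$. Minimality and \eqref{eq:cross} therefore give
\[
Db_{j+1}\geq e(B_{2^{j+1}})\geq2^j\,\frac D{2\kappa}\,b_j^{1-1/\kappa}.
\]
By the choice of $c_\kappa$, the bound $b_j\geq c_\kappa2^{\kappa j}$ thus implies $b_{j+1}\geq c_\kappa2^{\kappa(j+1)}$. As $b_0\geq1$, part (b) follows by induction.
\end{proof}

From now on $\kappa=14q$, and $(S,F)$ is one of these pieces. We equip it with a tree of scales, whose lowest level comes from a greedy cover.

Among the hyperedges of $F$, pick one that contains as many uncovered vertices as possible, and call the set of those vertices a \emph{cell}. Repeat until $S$ is partitioned into cells. Each cell lies in the hyperedge that was used to create it. Let $\sigma(v)$ be the size of the cell that contains $v$.

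\begin{lemma}\label{lem:cells}
Every $e\in F$ satisfies $\sum_{v\in e}\sigma(v)^{-2}\leq2$.
\end{lemma}

\begin{proof}
The cells are created in order of non-increasing size. Just before the first cell of size at most $t$ is created, all vertices with $\sigma(v)\leq t$ are uncovered, and $e$ contains at most $t$ uncovered vertices. So $e$ has at most $t$ vertices with $\sigma(v)\leq t$. If we list the vertices of $e$ in order of increasing $\sigma$, the $i$th one therefore has $\sigma\geq i$. Finally $\sum_ii^{-2}\leq2$.
\end{proof}

Let $Z_0$ contain one vertex from each cell. For $j\geq1$, let $Z_j$ be a maximal subset of $Z_{j-1}$ whose points are at distance more than $2^j$ from each other. Let $j_*$ be the first index with $|Z_{j_*}|=1$.

Put $z_{-1}(v)=v$, and let $z_0(v)$ be the point of $Z_0$ in the cell of $v$. For $1\leq j\leq j_*$, fix a map $Z_{j-1}\to Z_j$ that is the identity on $Z_j$ and moves each point by at most $2^j$. Let $z_j(v)$ be the image of $z_{j-1}(v)$ under this map. For $0\leq j\leq j_*$, and for $u,v$ in a common hyperedge of $F$, we have
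\begin{equation}\label{eq:dist}
\operatorname{dist}\big(z_{j-1}(v),z_j(v)\big)\leq2^j,\qquad\operatorname{dist}\big(z_{j-1}(u),z_{j-1}(v)\big)\leq2^{j+1}.
\end{equation}

For $j\geq1$ the balls of radius $2^{j-1}$ about the points of $Z_j$ are disjoint, and at most one of them has more than $|S|/2$ vertices. If $j<j_*$ there are at least two such balls, so Lemma~\ref{lem:pieces}(b) gives
\begin{equation}\label{eq:Zj}
|Z_j|\leq C_q\,2^{-14qj}\,|S|\qquad\text{for }0\leq j<j_*.
\end{equation}
The case $j=0$ is trivial. Finally, for $z\in Z_j$ let $\sigma_j(z)$ be the number of vertices $v$ with $z_j(v)=z$. Note that
\begin{equation}\label{eq:sigma}
\sigma_j(z_j(v))\geq\sigma(v),\qquad\sum_{z\in Z_j}\sigma_j(z)=|S|.
\end{equation}

\section{Light and heavy coordinates}\label{sec:heavy}

It remains to construct a net for a single piece. In this section $T$ and $\theta$ are arbitrary parameters as in Definition~\ref{def:tame}.

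\begin{proposition}\label{prop:piece}
Let $(S,F)$ be a piece as in Section~\ref{sec:growth}, and let $\beta\in(0,1)$. There is a finite set $\cN\subseteq\R^F$ with
\[
\log|\cN|\leq C_q\,(T/\theta)^{2q}\log(2/\beta)\,|S|
\]
and the following property. For every $(T,\theta)$-tame map $Y$ on $(S,F)$, there is $\widehat M\in\cN$ such that $|\widehat M_e-M_e(Y)|\leq22\theta$ for all but at most $\beta|F|$ hyperedges.
\end{proposition}

Proposition~\ref{prop:net} follows at once. Indeed, we take the product of these nets over the pieces of Lemma~\ref{lem:pieces}, and assign the value $0$ to the discarded hyperedges. By part (a) of that lemma, the sizes $|S|$ of the pieces add up to at most $2m/D$.

To prove Proposition~\ref{prop:piece}, fix a tame map $Y:S\to\R^I$ and put
\[
\theta_j=4^{-j}\theta,\qquad Q_j=(2\cdot8^j\,T/\theta)^q.
\]
A coordinate of a vector is \emph{heavy at level $j$} if its absolute value is at least $\theta_j$, and \emph{light} otherwise. A vector with $\ell^q$-norm at most $2^{j+1}T$ has at most $Q_j$ coordinates that are heavy at level $j$.

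\subsection{Discarding light coordinates}

For $v\in S$ and $0\leq j\leq j_*$, let
\[
\Delta_j(v)=Y(z_{j-1}(v))-Y(z_j(v)).
\]
Let $\overline\Delta_j(v)$ be the result of rounding each coordinate of $\Delta_j(v)$ towards zero, to a multiple of $\theta_j$. This sends the light coordinates to zero. By \eqref{eq:dist}, $\overline\Delta_j(v)$ has at most $Q_j$ non-zero coordinates, and each is $\theta_j$ times an integer of absolute value at most $Q_j$.

For $j\geq1$ the vector $\overline\Delta_j(v)$ depends only on $z_{j-1}(v)$. The vector $\overline\Delta_0(v)$ is supported in $K_f$, where $f$ is the hyperedge that created the cell of $v$.

Consider $e\in F$. Fix a vertex $v_e\in e$ at which $\sigma$ is largest; this choice does not depend on $Y$. For $v\in e$ and $-1\leq j\leq j_*$, put
\[
U_j(v)=Y(z_j(v))-Y(z_j(v_e)).
\]
Then $U_{j_*}(v)=0$, $U_{-1}(v)=Y(v)-Y(v_e)$, and $U_{j-1}(v)=U_j(v)+\Delta_j(v)-\Delta_j(v_e)$.

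We imitate this recursion with the rounded vectors. Let $\Theta_j$ be the operation that replaces by zero each coordinate of absolute value less than $6\theta_j$. Define $\widetilde U_{j_*}(v)=0$ and
\begin{equation}\label{eq:rec}
\widetilde U_{j-1}(v)=\Theta_j\big(\widetilde U_j(v)+\overline\Delta_j(v)-\overline\Delta_j(v_e)\big),\qquad0\leq j\leq j_*.
\end{equation}

\begin{lemma}\label{lem:rec}
For $0\leq j\leq j_*$ we have $\|\widetilde U_{j-1}(v)-U_{j-1}(v)\|_\infty\leq11\theta_j$, and the support of $\widetilde U_{j-1}(v)$ has at most $Q_j$ elements. Moreover $\widetilde U_{-1}(v)$ is supported in $K_e$.
\end{lemma}

\begin{proof}
We argue by downward induction on $j$. The vector to which $\Theta_j$ is applied in \eqref{eq:rec} differs from $U_{j-1}(v)$ by at most $11\theta_{j+1}+2\theta_j\leq5\theta_j$ in each coordinate. Applying $\Theta_j$ adds an error of at most $6\theta_j$, which proves the first claim.

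If a coordinate survives $\Theta_j$, then the same coordinate of $U_{j-1}(v)$ is heavy at level $j$. By \eqref{eq:dist} we have $\|U_{j-1}(v)\|_q\leq2^{j+1}T$, so there are at most $Q_j$ such coordinates. When $j=0$, each of them satisfies $|y^k(v)-y^k(v_e)|\geq\theta$, and hence lies in $K_e$.
\end{proof}

Consequently the number
\begin{equation}\label{eq:Mtilde}
\widetilde M_e=\max_{k\in I}\ \max_{u,v\in e}\big|\widetilde U_{-1}(u)_k-\widetilde U_{-1}(v)_k\big|
\end{equation}
differs from $M_e(Y)$ by at most $22\theta$.

\subsection{Naming heavy coordinates}

The set $I$ may be arbitrarily large, so we cannot afford to say which coordinates are heavy. Instead we give each $k\in I$ a \emph{name}, which is an infinite binary sequence, and we record only a short prefix of it. For $j\geq0$ and $t\geq1$, let
\[
b(j,t)=\big\lceil\log_2\big(\beta^{-1}\,2^{j+7}\,Q_{j+1}^2\,t^2\big)\big\rceil.
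\]
This is non-decreasing in both variables. The \emph{record} of $Y$, for a given choice of names, consists of the following data.
\begin{itemize}
\item For each cell, of size $t$ and created by the hyperedge $f$: a list of the prefixes of length $b(0,t)$ of the names of the elements of $K_f$, together with the corresponding coordinates of $\overline\Delta_0(v)$ for every $v$ in the cell.
\item For each $1\leq j\leq j_*$ and $z\in Z_{j-1}$: a list of the non-zero coordinates of $\overline\Delta_j(z)$, each given by its value and by the prefix of length $b(j,\sigma_{j-1}(z))$ of its name.
\end{itemize}

\begin{lemma}\label{lem:records}
The logarithm of the number of possible records, over all $I$, all tame $Y$ and all choices of names, is at most $C_qQ_0^2\log(2/\beta)|S|$.
\end{lemma}

\begin{proof}
We have $b(j,t)\leq C_q\big(\log Q_j+\log(2/\beta)+\log t\big)$. A cell of size $t$ contributes at most $Q_0$ prefixes, and at most $tQ_0$ integers of absolute value at most $Q_0$. The logarithm of the number of possibilities for it is thus at most $C_qQ_0^2\log(2/\beta)\,t$. The sizes of the cells add up to $|S|$.

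For $j\geq1$, a point $z\in Z_{j-1}$ contributes at most $Q_j$ prefixes and integers. The logarithm of the number of possibilities for it is at most $C_qQ_j^2\log(2/\beta)\sqrt{\sigma_{j-1}(z)}$. By the Cauchy--Schwarz inequality, \eqref{eq:Zj} and \eqref{eq:sigma},
\[
\sum_{j=1}^{j_*}Q_j^2\sum_{z\in Z_{j-1}}\sqrt{\sigma_{j-1}(z)}\leq\sum_{j=1}^{j_*}2^{6qj}Q_0^2\sqrt{|Z_{j-1}|\,|S|}\leq C_qQ_0^2|S|\sum_{j\geq1}2^{-qj}.\qedhere
\]
\end{proof}

\subsection{Recovering the diameters}

For $\xi\in\R^I$, let $h_b\xi$ be the vector indexed by binary words of length $b$ whose entry at a word is the sum of the $\xi_k$ over all $k$ whose name begins with that word. The map $h_b$ is linear, and $h_b\xi$ determines $h_{b'}\xi$ for all $b'\leq b$.

Let $v\in e\in F$, and write $b_j=b(j,\sigma(v))$. Since $\sigma(v_e)\geq\sigma(v)$, it follows from \eqref{eq:sigma} that the record determines both $h_{b_j}\overline\Delta_j(v)$ and $h_{b_j}\overline\Delta_j(v_e)$. We may therefore carry out the following computation using the record alone.

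Start with the zero vector. For $j=j_*,\dots,0$ in turn, shorten the words indexing the current vector to length $b_j$, summing the entries that become identified; then add $h_{b_j}\overline\Delta_j(v)-h_{b_j}\overline\Delta_j(v_e)$, and apply $\Theta_j$. At the end, shorten the words to length $b(0,1)$, and call the result $\widehat U(v)$. Finally put
\[
\widehat M_e=\max_{u,v\in e}\|\widehat U(u)-\widehat U(v)\|_\infty.
\]
Let $\cN$ be the set of vectors $\widehat M\in\R^F$ that arise from all possible records. By Lemma~\ref{lem:records}, it has the size required in Proposition~\ref{prop:piece}.

Say that $e$ is \emph{well named} if the following two conditions hold.
\begin{itemize}
\item[(i)] For every $v\in e$ and $0\leq j\leq j_*$, the elements of
\[
I_j(v)=\supp\widetilde U_j(v)\cup\supp\overline\Delta_j(v)\cup\supp\overline\Delta_j(v_e)
\]
have names with distinct prefixes of length $b(j,\sigma(v))$.
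\item[(ii)] The elements of $K_e$ have names with distinct prefixes of length $b(0,1)$.
\end{itemize}

\begin{lemma}\label{lem:decode}
If $e$ is well named, then $\widehat M_e=\widetilde M_e$.
\end{lemma}

\begin{proof}
By (i), the map $h_{b_j}$ only relabels the coordinates of vectors supported in $I_j(v)$, so it commutes with $\Theta_j$ on such vectors. Comparing with \eqref{eq:rec}, we see by downward induction that the vector obtained at step $j$ is $h_{b_j}\widetilde U_{j-1}(v)$. Hence $\widehat U(v)=h_{b(0,1)}\widetilde U_{-1}(v)$.

By Lemma~\ref{lem:rec}, all the vectors $\widetilde U_{-1}(v)$ with $v\in e$ are supported in $K_e$. By (ii), $h_{b(0,1)}$ only relabels the coordinates in $K_e$. The claim now follows from \eqref{eq:Mtilde}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:piece}]
Choose the names independently and uniformly at random. The sets $I_j(v)$ and $K_e$ do not depend on the names. They satisfy $|I_j(v)|\leq3Q_{j+1}$ and $|K_e|\leq Q_0$. By Lemma~\ref{lem:cells}, the probability that (i) fails for a given $e$ is at most
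\[
\sum_{v\in e}\sum_{j\geq0}\frac92\,Q_{j+1}^2\,2^{-b(j,\sigma(v))}\leq\frac{9\beta}{256}\sum_{v\in e}\sigma(v)^{-2}\sum_{j\geq0}2^{-j}\leq\frac\beta2.
\]
The probability that (ii) fails is at most $Q_0^2\,2^{-b(0,1)}\leq\beta/2$.

So for some choice of names, all but at most $\beta|F|$ hyperedges are well named. For each of these, Lemmas~\ref{lem:rec} and~\ref{lem:decode} give $|\widehat M_e-M_e(Y)|\leq22\theta$.
\end{proof}

This establishes Proposition~\ref{prop:net}, and with it Theorems~\ref{thm:width} and~\ref{thm:main}.

\begin{thebibliography}{KKTY21}

\bibitem[ABKS21]{ABKS} D.~Adil, B.~Bullins, R.~Kyng and S.~Sachdeva, \emph{Almost-linear-time weighted $\ell_p$-norm solvers in slightly dense graphs via sparsification}, ICALP 2021.

\bibitem[AKO11]{AKO} A.~Andoni, R.~Krauthgamer and K.~Onak, \emph{Streaming algorithms via precision sampling}, FOCS 2011.

\bibitem[BST19]{BST} N.~Bansal, O.~Svensson and L.~Trevisan, \emph{New notions and constructions of sparsification for graphs and hypergraphs}, FOCS 2019.

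\bibitem[BSS12]{BSS} J.~Batson, D.~A. Spielman and N.~Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. \textbf{41} (2012).

\bibitem[Bec81]{Beck} J.~Beck, \emph{Roth's estimate of the discrepancy of integer sequences is nearly sharp}, Combinatorica \textbf{1} (1981).

\bibitem[BK96]{BK} A.~A. Bencz\'ur and D.~R. Karger, \emph{Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time}, STOC 1996.

\bibitem[BLM89]{BLM} J.~Bourgain, J.~Lindenstrauss and V.~Milman, \emph{Approximation of zonoids by zonotopes}, Acta Math. \textbf{162} (1989).

\bibitem[BT87]{BT} J.~Bourgain and L.~Tzafriri, \emph{Invertibility of ``large'' submatrices with applications to the geometry of Banach spaces and harmonic analysis}, Israel J. Math. \textbf{57} (1987).

\bibitem[CKN20]{CKN} Y.~Chen, S.~Khanna and A.~Nagda, \emph{Near-linear size hypergraph cut sparsifiers}, FOCS 2020.

\bibitem[DM19]{DM} C.~Dru\c{t}u and J.~M. Mackay, \emph{Random groups, random graphs and eigenvalues of $p$-Laplacians}, Adv. Math. \textbf{341} (2019); arXiv:1607.04130.

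\bibitem[FKS89]{FKS} J.~Friedman, J.~Kahn and E.~Szemer\'edi, \emph{On the second eigenvalue in random regular graphs}, STOC 1989.

\bibitem[IW17]{IW} P.~Indyk and T.~Wagner, \emph{Near-optimal (Euclidean) metric compression}, SODA 2017.

\bibitem[JLLS23]{JLLS} A.~Jambulapati, J.~R. Lee, Y.~P. Liu and A.~Sidford, \emph{Sparsifying sums of norms}, FOCS 2023.

\bibitem[JLS23]{JLS} A.~Jambulapati, Y.~P. Liu and A.~Sidford, \emph{Chaining, group leverage score overestimates, and fast spectral hypergraph sparsification}, STOC 2023.

\bibitem[KK21]{KaK} L.~Kalman and R.~Krauthgamer, \emph{Flow metrics on graphs}, preprint, 2021.

\bibitem[KKTY21]{KKTY} M.~Kapralov, R.~Krauthgamer, J.~Tardos and Y.~Yoshida, \emph{Spectral hypergraph sparsifiers of nearly linear size}, FOCS 2021.

\bibitem[KK15]{KoK} D.~Kogan and R.~Krauthgamer, \emph{Sketching cuts in graphs and hypergraphs}, ITCS 2015.

\bibitem[KS94]{KS} J.~Koml\'os and E.~Szemer\'edi, \emph{Topological cliques in graphs}, Combin. Probab. Comput. \textbf{3} (1994).

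\bibitem[Lee23]{Lee} J.~R. Lee, \emph{Spectral hypergraph sparsification via chaining}, STOC 2023.

\bibitem[RR20]{RR1} V.~Reis and T.~Rothvoss, \emph{Linear size sparsifier and the geometry of the operator norm ball}, SODA 2020.

\bibitem[RR26]{RR2} V.~Reis and T.~Rothvoss, \emph{Linear-size $\ell_1$ sparsifiers}, preprint, 2026.

\bibitem[SY19]{SY} T.~Soma and Y.~Yoshida, \emph{Spectral sparsification of hypergraphs}, SODA 2019.

\bibitem[ST11]{ST} D.~A. Spielman and S.-H. Teng, \emph{Spectral sparsification of graphs}, SIAM J. Comput. \textbf{40} (2011).

\end{thebibliography}

\end{document}
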